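# Counting Homomorphisms from Planar Graphs of Bounded Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every degree bound $\Delta\ge3$, we classify the complexity of counting homomorphisms with nonnegative algebraic weights from planar graphs of maximum degree $\Delta$. The problem is #P-hard unless, on each component of the target, the moments of order at most $\Delta$ are those of independent zero-field Ising models. In that case the FKT algorithm solves it. Each $\Delta$ gives a different tractable class, so no universal degree bound exists in the plane. For unweighted targets, every hard problem remains hard on planar graphs of degree four, and four cannot be replaced by three. The main tool is a hardness criterion in the Lie algebra generated by planar gadgets.

## 1 Introduction

Let $M$ be a symmetric $q\times q$ matrix with nonnegative entries, and let $\mu_1,\dots,\mu_q$ be positive vertex weights. The *partition function* of a graph $G=(V,E)$ is
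$$Z_{M,\mu}(G)=\sum_{\xi:V\to[q]}\ \prod_{v\in V}\mu_{\xi(v)}\prod_{vw\in E}M_{\xi(v)\xi(w)} .$$
If $M$ is the adjacency matrix of a graph $H$ and $\mu\equiv1$, this is the number of homomorphisms from $G$ to $H$. Write $\mathrm{GH}_\Delta(M,\mu)$ for the problem of computing it on simple graphs of maximum degree at most $\Delta$, and $\mathrm{PlGH}_\Delta(M,\mu)$ for the restriction to planar graphs.

Dyer and Greenhill [10] classified the unweighted problems, and Bulatov and Grohe [3] the nonnegative ones. Each hard problem stays hard under some degree bound depending on the target [10, 13]. Dyer and Greenhill conjectured that degree three suffices for unweighted targets. Govorov, Cai and Dyer [13] asked whether a universal bound exists for nonnegative weights.

On planar inputs, the FKT algorithm [11, 14] also solves the Ising model without a field. Planar classifications were first obtained for small domains [5, 6] and for special families of matrices [7, 8]. Liu and Meng [15] and Cai and Tang [9] then treated all nonnegative matrices, for inputs of unrestricted degree.

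Their reductions use parallel edges, which raise degrees. This is a real obstacle when $M$ is singular. A vertex of degree $k$ sees only the $k$-th moments of the functions in the range of $M$. At degree three these moments define a product that need not be associative, and then it is not the pointwise product on any set of colors.

We settle the planar problem for every $\Delta\ge3$. Our first result is the classification (Theorem 16). Either $Z_{M,\mu}$ is easy on all graphs, or it is hard at degree $\Delta$ but solved there by FKT on planar graphs, or it is hard on planar graphs of degree $\Delta$. The criterion is a finite list of moment identities. On general graphs the same theorem gives hardness at degree three.

Our second result describes the dependence on $\Delta$ (Theorem 17 and Corollary 18). For every $\Delta\ge3$, some matrix is tractable on planar graphs of degree $\Delta$ and hard at degree $\Delta+1$. For unweighted targets the optimal universal bound is four: homomorphisms to the path on five vertices can be counted efficiently from planar graphs of degree three. Large $\Delta$ recovers the classification of [9, 15] for algebraic weights. Our proof does not use that classification.

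The proof works with the algebraic group of invertible operators obtained from planar gadgets by interpolation. Asymptotics of one-parameter families give elements of its Lie algebra. We show that a single element of a certain kind, called an *interaction*, implies #P-hardness (Theorem 9). Without interactions, gadgets are determined by their marginals (Lemma 10). This forces associativity and a star–triangle relation, which lead to the Ising structure.

Several ingredients come from earlier work. Interpolation subject to multiplicative relations among eigenvalues, and the analysis of real matrix powers, are due to Cai and Maran [5, 6] and Cai, Maran and Tang [7]. A linear space of logarithms of gadgets appears in [9]. The support graph and distance kernel in Section 4.2 follow [15], and the pinning step in Lemma 1 adapts one in [15]. Groups generated by planar gadgets were used to simulate circuits in [1].

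## 2 Preliminaries

All fixed weights are algebraic, and arithmetic is exact in a fixed number field. We write $\le$ for polynomial-time Turing reducibility and $\circ$ for the entrywise product. For $t\in\mathbb R^D$ and $S\subseteq[D]$, put $t^S=\prod_{l\in S}t_l$. Standard facts about linear algebraic groups can be found in [2]. Lemmas 1–3 are proved in Appendix A.

### 2.1 Blocks and Networks

A *block* of $M$ is a connected component of its support graph that contains an edge or a loop. Its *sides* $W_1,W_2$ are its two color classes if it is bipartite. Otherwise both sides are its whole vertex set. We fix a block and $\Delta\ge3$ until Section 5.

Give the functions on a side $W$ the inner product $\sum_{i\in W}\mu_if(i)g(i)$. Define $B:\mathbb R^{W_2}\to\mathbb R^{W_1}$ by $(Bg)(i)=\sum_jM_{ij}\mu_jg(j)$, and let $R$ be its range.

If the block is not bipartite, put $A=B|_R$. If it is bipartite, put $A=(BB^*)^{1/2}|_R$, and extend each $f\in R$ to $W_2$ by the isometry $B^*A^{-1}$. In both cases, an orthonormal eigenbasis $(f_\alpha)$ of $A$ with eigenvalues $\lambda_\alpha$ satisfies
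$$M_{ij}=\sum_\alpha\lambda_\alpha f_\alpha(i)f_\alpha(j)\qquad(i\in W_1,\ j\in W_2).\tag{1}$$
Define symmetric tensors on $R$ by
$$T^W_k(f_1,\dots,f_k)=\sum_{i\in W}\mu_if_1(i)\cdots f_k(i),$$
and let $\mathcal F$ consist of $A$ and all $T_k^W$ with $1\le k\le\Delta$. Note that $T^W_2$ is the inner product.

By the Perron–Frobenius theorem, $A$ has a simple eigenvalue $\lambda>0$ that exceeds all others in absolute value. Its eigenvector $u$ is positive on both sides. Hence $T_1^W(u)>0$, and $T_k^W(\cdot,\cdot,u,\dots,u)$ is positive definite for $k\ge2$.

A *network* is a graph whose nodes carry tensors and whose edges, called *wires*, are contracted with the inner product. We extend this product bilinearly to complex tensors. An operator on $R^{\otimes k}$ has $k$ wires entering from below and $k$ leaving above. Let $\mathrm{PlHolant}(\mathcal B)$ be the problem of evaluating plane networks with tensors from $\mathcal B$.

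**Lemma 1.** $\mathrm{PlHolant}(\mathcal F)\le\mathrm{PlGH}_\Delta(M,\mu)$. The same holds with planarity dropped on both sides.

### 2.2 Gadgets and Interpolation

Let $\mathcal A$ be the smallest set of tensors that contains $\mathcal F$ and is closed under:

1. forming planar gadgets and multiplying by algebraic scalars;
2. taking a point with algebraic entries in the Zariski closure of the monoid generated by finitely many operators on $R^{\otimes k}$.

In particular, $\mathcal A$ is closed under inverses. Since $\mathcal F$ consists of real symmetric tensors, $\mathcal A$ is also closed under mirror images and complex conjugation.

**Lemma 2.** For every finite $\mathcal B\subset\mathcal A$, $\mathrm{PlHolant}(\mathcal B)\le\mathrm{PlHolant}(\mathcal F)$. The same holds with planarity dropped on both sides.

Consider the groups generated by finitely many invertible operators on $R^{\otimes k}$ that lie in $\mathcal A$. Among the identity components of their Zariski closures, let $\mathcal G_k$ have the largest dimension. Joining generating sets shows that it contains all the others. Thus $\mathcal G_k$ and its Lie algebra $\mathfrak g_k$ are defined over $\overline{\mathbb Q}$ and are stable under transposition and complex conjugation.

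**Lemma 3.**

(a) Every algebraic point of the Zariski closure of $\mathcal G_k$ in the space of all operators lies in $\mathcal A$.

(b) If $g\in\mathcal A$ is a real positive definite operator on $R^{\otimes k}$, then $\log g\in\mathfrak g_k$.

(c) Let $g(z)$ be an operator on $R^{\otimes k}$ with entries in $\overline{\mathbb Q}(z)$. Suppose $g(0)=I$, and $g(z)\in\mathcal A$ for all but finitely many rational $z$. Then $g(z)\in\mathcal G_k$ whenever it is defined and invertible, and all Taylor coefficients of $\log g(z)$ lie in $\mathfrak g_k$.

(d) Let $B_0,\dots,B_r$ be positive semidefinite operators on $R$ with positive definite sum, and let $w_0<\dots<w_r$. Suppose $\sum_j\varepsilon^{w_j}B_j\in\mathcal A$ along a sequence $\varepsilon\to0^+$. Put $F_j=\operatorname{range}(B_0+\dots+B_j)$ and $F_{-1}=0$, and let $P_j$ be the orthogonal projection onto $F_j\cap F_{j-1}^\perp$. Then $\sum_jw_jP_j\in\mathfrak g_1$.

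### 2.3 A Unit and a Grading

The powers of $A/\lambda$ converge to a multiple of $u\otimes u$. Contracting one wire with $T_1^{W_1}$ gives $u\in\mathcal A$. Put $T=T_3^{W_1}$ and $L=T(\cdot,\cdot,u)$. By Lemma 3, $L^{\pm1/2}\in\mathcal A$. With $c=\|L^{1/2}u\|$, define a product on $R$ and a vector $e$ by
$$\langle xy,z\rangle=c\,T(L^{-1/2}x,L^{-1/2}y,L^{-1/2}z),\qquad e=L^{1/2}u/c.\tag{2}$$
The product is commutative, $e$ is its unit, and $\|e\|=1$. Both lie in $\mathcal A$. Multiplication by $a\in R$ is a symmetric operator $L_a$. We do not assume associativity.

**Lemma 4.** There is a real symmetric algebraic $N\in\mathfrak g_1$, with nonnegative integer eigenvalues, whose eigenspaces $R_j=\ker(N-jI)$ satisfy
$$R_0=\mathbb Re,\qquad R_iR_j\subseteq R_0+\dots+R_{i+j}.$$

*Proof.* Apply Lemma 3(d) to $L^{1/2}(A/\lambda)^{2\theta}L^{1/2}$, with $\theta=1,2,\dots$ and $\varepsilon=\exp(-\theta)$. We obtain $Y=\sum_jw_jP_j\in\mathfrak g_1$, where $w_0=0$, $P_0=ee^{\mathsf T}$, and all $P_j$ are algebraic.

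The Zariski closure of $\{\exp(tY)\}$ is the torus cut out by the integer linear relations among the $w_j$. So we may replace $(w_j)$ by any vector satisfying these relations. Choose a nearby rational vector and clear denominators. The resulting operator has all the stated properties except possibly the last.

Among such operators choose $N$ of least trace. Let $a,b$ range over an orthonormal eigenbasis, with eigenvalues $|a|,|b|$. Two product nodes joined by two wires, each carrying $\varepsilon^N$, give
$$\sum_{a,b}\varepsilon^{|a|+|b|}(ab)(ab)^{\mathsf T}.$$
For this family, $F_j=\sum_{i+i'\le j}R_iR_{i'}$ contains $R_0+\dots+R_j$, and $F_0=R_0$. Lemma 3(d) gives another candidate for $N$, with trace $\sum_{j\ge0}\operatorname{codim}F_j$. Minimality forces $F_j=R_0+\dots+R_j$ for all $j$. ∎

Fix this $N$ and a real algebraic orthonormal eigenbasis containing $e$. Sums over $a$ range over this basis, and $|a|$ is the *degree* of $a$. We have $z^N\in\mathcal A$ for every algebraic $z$.

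An operator has *weight* $j$ if it maps each $R_i$ into $R_{i+j}$. By Lemma 4 and symmetry, the components of $L_a$ have weights between $-|a|$ and $|a|$. Write $a^\pm$ for the components of weight $\pm|a|$. Then
$$(a^+)^{\mathsf T}=a^-,\qquad a^+e=a,\qquad a^-x=\langle a,x\rangle e\quad(x\in R_{|a|}).$$

**Lemma 5.** For every algebraic $z$, the operator $h(z)=\sum_az^{|a|}a^-\otimes a^+$ lies in $\mathcal A$.

*Proof.* A rung between two wires gives $\rho(y)=\sum_ay^{|a|}L_a\otimes L_a$, with $\rho(0)=I$. By Lemma 3, for all but finitely many $\delta$,
$$(\delta^N\otimes\delta^{-N})\,\rho(z\delta^2)\,(\delta^{-N}\otimes\delta^N)\in\mathcal G_2 .$$
Here the component of $L_a\otimes L_a$ with weights $(i,j)$ carries the factor $\delta^{2|a|+i-j}$. The limit as $\delta\to0$ is therefore $h(z)$. Apply Lemma 3(a). ∎

### 2.4 Hardness Source

**Lemma 6** ([3]). If a symmetric algebraic matrix has positive entries and rank at least two, then its partition function is #P-hard on general graphs.

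## 3 A Hardness Criterion

In this section we show that one interaction makes $\mathrm{PlHolant}(\mathcal F)$ hard. We first obtain projections on the lowest degrees that the interaction affects (Lemma 8). We then confine a planar circuit to these degrees and make it simulate qubits (Theorem 9).

For $i=(i_1,\dots,i_k)$, put $R_i=R_{i_1}\otimes\dots\otimes R_{i_k}$. We order these tuples lexicographically. An operator *conserves degrees* if it preserves every $R_i$.

**Definition 7.** An *interaction* is a nonzero $X\in\mathfrak g_2$ that conserves degrees and vanishes on $e\otimes R+R\otimes e$.

### 3.1 Projections

**Lemma 8.** Let $k\in\{1,2\}$, and let $d$ be a $k$-tuple of positive integers. Suppose $Y\in\mathfrak g_k$ conserves degrees, vanishes on $R_i$ for all $i<d$, and restricts to a real algebraic normal operator on $R_d$. Let $P$ be the orthogonal projection of $R_d$ onto $YR_d$.

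Then for every algebraic $s\ne-1$, some invertible operator in $\mathcal A$ conserves degrees, equals $I$ on $R_i$ for all $i<d$, and equals $I+sP$ on $R_d$.

*Proof.* Let $\mathcal K$ be the group of elements of $\mathcal G_k$ that conserve degrees and equal $I$ on $R_i$ for all $i<d$. Let $\mathcal H$ be its image under restriction to $R_d$, with Lie algebra $\mathfrak h$. Both are algebraic groups over $\overline{\mathbb Q}$, and $Y|_{R_d}\in\mathfrak h$. We claim that
$$g|_{R_d}-I\in\mathfrak h\qquad\text{for all }g\in\mathcal K.\tag{3}$$
By density we may assume that $g$ is algebraic.

Start a new wire in the state $e$, immediately to the right of wire 1. Apply $h(z)$ to these two wires. Apply $g$, with the new wire in place of wire 1. Then apply $h(1)^{\mathsf T}$ and end the new wire with $e$. This planar gadget has operator
$$b_g(z)=\sum_{a,a'}z^{|a|}\,(a'^+a^-)\otimes g_{a'a},$$
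where $g_{a'a}$ is the $(a',a)$ block of $g$ with respect to its first factor. It conserves degrees, and $b_g(0)=I$.

On $R_i$ with $i\le d$, only terms with $|a|\le i_1$ contribute. In these terms $g$ acts as the identity, unless $i=d$ and $|a|=d_1$. In that case $a'^+a^-x=\langle a,x\rangle a'$. Hence $b_g(z)-b_I(z)$ vanishes on $R_i$ for $i<d$, and equals $z^{d_1}(g-I)$ on $R_d$.

By Lemma 3(c), $b_I(z)^{-1}b_g(z)$ is a curve in $\mathcal K$. Its restriction to $R_d$ is $I+z^{d_1}(g-I)+O(z^{d_1+1})$, which proves (3).

It follows that $\mathfrak h$ contains $\exp(tY)|_{R_d}-I$ for all $t$. These operators span a space containing $P$, so $I+sP\in\mathcal H$. This point has an algebraic preimage in $\mathcal K$. ∎

### 3.2 Interaction Criterion

**Theorem 9.** If there is an interaction, then $\mathrm{PlHolant}(\mathcal F)$ is #P-hard.

*Proof.* Let $d=(d_1,d_2)$ be least such that some interaction is nonzero on $R_d$. Then $d_1,d_2\ge1$. The interactions and $0$ form a space defined over $\overline{\mathbb Q}$ and stable under transposition and conjugation. So we may take this interaction real, algebraic, and either symmetric or antisymmetric.

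Lemma 8 gives a nonzero real orthogonal projection $Q$ on $R_d$ and degree-conserving operators $V_1,V_{-2}\in\mathcal A$ such that
$$V_s=I\ \text{ on }R_i\ \ (i<d),\qquad V_s=I+sQ\ \text{ on }R_d .$$
Let $U_1\subseteq R_{d_1}$ and $U_2\subseteq R_{d_2}$ be the ranges of the partial traces $\operatorname{Tr}_2Q$ and $\operatorname{Tr}_1Q$. Let $p_1,p_2$ be the orthogonal projections onto them. Then $Q$ is supported on $U_1\otimes U_2$.

Closing the second wire of $V_1$ gives the planar gadget
$$c(z)=\operatorname{Tr}_2[(I\otimes z^N)V_1]\big/\operatorname{Tr}z^N .$$
The coefficient of $z^{d_2}$ in $\log(c(z)c(0)^{-1})$ lies in $\mathfrak g_1$ and conserves degrees. It vanishes below degree $d_1$ and equals $\operatorname{Tr}_2Q$ on $R_{d_1}$. Closing the first wire instead, and taking the coefficient of $z^{d_1}$, gives an element that vanishes below degree $d_2$ and equals $\operatorname{Tr}_1Q$ on $R_{d_2}$. By Lemma 8, for $j=1,2$ there is a degree-conserving $g_j\in\mathcal A$ that equals $I$ below degree $d_j$ and $I+p_j$ on $R_{d_j}$.

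Take $2n$ parallel wires, with $n\ge3$ odd, and group them into $n$ *tracks* of two adjacent wires. Odd tracks have type 1 and even tracks have type 2. A *circuit* is a product of two kinds of gates:

- A *track gate* acts on one track and conserves the sum of its two degrees.
- A *gap gate* is a copy of $V_s$ on the two adjacent wires of consecutive tracks. It is mirrored if necessary, so that its first factor lies in the odd track.

We use only finitely many different gates, all in $\mathcal A$. The trace of a circuit is a plane network, so Lemma 2 lets us compute it with the oracle.

**Step 1: fixing the degree of every track.** For a circuit $C$ and a set $F$ of gaps, let $C_F$ be $C$ with all gates across these gaps deleted. Let $\Lambda(x,y)$ apply $x^N$ to every wire of an odd track and $y^N$ to every other wire. Consider
$$\sum_F(-1)^{|F|}\operatorname{Tr}\big(C_F\Lambda(x,y)\big).\tag{4}$$
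Each trace factors over the intervals of tracks between the gaps in $F$. There are $O(n^2)$ intervals. Each contributes a polynomial of degree $O(n)$, which we interpolate using powers of $2^N$. Dynamic programming over the last gap in $F$ then computes (4).

Split the traces according to the total degrees $(m_1,\dots,m_n)$ of the tracks. Suppose the two tracks at some gap satisfy $(m_{\rm odd},m_{\rm even})<d$. Then all gates across that gap act as the identity, and the terms of (4) cancel in pairs.

In every surviving term, each odd track therefore has degree at least $d_1$. Taking the coefficient of $x^{d_1(n+1)/2}$ forces equality. Each even track then has degree at least $d_2$, and taking the coefficient of $y^{d_2(n-1)/2}$ forces equality again. Thus we can compute
$$\Theta(C)=\sum_F(-1)^{|F|}\operatorname{Tr}_{\mathcal V}C_F,$$
where $\mathcal V$ is the subspace on which every track of type $j$ has total degree $d_j$.

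**Step 2: one qubit per track.** On a track of type $j$ and total degree $d_j$, the gate $g_j\otimes g_j$ equals $I+\Pi$. Here $\Pi$ is the orthogonal projection onto
$$(U_j\otimes e)\oplus(e\otimes U_j)\cong U_j\otimes\mathbb C^2 .$$
Since $(I+\Pi)^r=I+(2^r-1)\Pi$, we can interpolate in $2^r-1$ and take the leading coefficient. This lets us use $\Pi$ as a track gate in $\Theta$. Insert it on every track before and after every gate.

We have
$$\Pi h(z)\Pi=I_{U_j}\otimes\begin{pmatrix}1&0\\z^{d_j}&1\end{pmatrix}.$$
These matrices and their transposes generate $\mathrm{SL}_2(\overline{\mathbb Q})$. So, up to known nonzero scalars, we can apply the NOT and Hadamard gates to each qubit.

**Step 3: two-qubit gates.** A gap gate $V_s$ now applies $I+sQ$ to the two $U$-factors for one value of the two qubits. For the other three values it is the identity. Conjugation by NOT gates selects any of the four values.

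Use $V_1^r$ once for each value. The product is $I+(2^r-1)Q$, regardless of the qubits. Call this product a *brick*. Suppose every gap contains a brick, and there are $b$ bricks in all. Take the coefficient of $(2^r-1)^b$ in $\Theta$. Only $F=\emptyset$ contributes, and every brick becomes $Q$.

Following a brick by one more gap gate, controlled on the value $(1,1)$, turns it into $Q\otimes\operatorname{diag}(1,1,1,1+s)$. Arrange the bricks in $2m$ full layers, alternately on the odd and the even gaps. We can then compute
$$\operatorname{Tr}\big((Q_{\rm o}Q_{\rm e})^m\big)\cdot\operatorname{Tr}K.\tag{5}$$
Here $Q_{\rm o}$ and $Q_{\rm e}$ are the products of the copies of $Q$ over the odd and the even gaps. The operator $K$ is any qubit circuit on this layout built from NOT, Hadamard, $\operatorname{diag}(1,1,1,-1)$ and $\operatorname{diag}(1,1,1,2)$.

**Step 4: the first factor in (5) is positive.** Define $\Psi(Y)=\operatorname{Tr}_1[Q(Y\otimes I)]$, a map from symmetric operators on $U_1$ to symmetric operators on $U_2$. Its adjoint for the trace inner product is $\Psi^*(Y)=\operatorname{Tr}_2[Q(I\otimes Y)]$. Tracing out the tracks from left to right gives
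$$\operatorname{Tr}(Q_{\rm o}Q_{\rm e})=\big\langle I,(\Psi^*\Psi)^{(n-1)/2}I\big\rangle>0,$$
because $\Psi(I)\ne0$. So $Q_{\rm o}Q_{\rm e}Q_{\rm o}$ is positive semidefinite and nonzero. The trace of its $m$-th power is the first factor in (5), which is therefore positive. We compute this factor by taking $K=I$, and so obtain $\operatorname{Tr}K$ in general.

Hadamard gates and $\operatorname{diag}(1,1,1,-1)$ give controlled NOT gates, and hence swaps of adjacent qubits. Take any graph on $n$ vertices, padded with isolated vertices so that $n\ge3$ is odd. For each edge, swap its two qubits together, apply $\operatorname{diag}(1,1,1,2)$, and undo the swaps. Then $\operatorname{Tr}K$ is the partition function of $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$ on that graph. Lemma 6 completes the proof. ∎

## 4 Blocks without Interactions

Throughout this section we assume that there is no interaction. We show that $R$ is the algebra of functions on a cube, and that every member of $\mathcal F$ has Ising form (Proposition 14).

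### 4.1 Rigidity

**Lemma 10.** Let $P,P'\in\mathcal A$ be real tensors of arity $k\ge3$ that agree whenever some argument is $e$. Suppose $P(x,e,\dots,e,y)=\langle x,y\rangle$. Then $P=P'$.

*Proof.* For a tuple $\alpha$ of $k-2$ basis vectors, let $|\alpha|$ be the sum of their degrees, and let $P_\alpha$ be the operator $P(\cdot,\alpha,\cdot)$. Put $D_\alpha=P_\alpha-P'_\alpha$. Suppose some $D_\alpha\ne0$, and let $m\ge1$ be the least degree of such an $\alpha$.

Place $P$ on one wire and the mirror image of $P'$ on the next. Join their middle $k-2$ wires in order, each through $z^N$. This planar gadget is
$$g_{PP'}(z)=\sum_\alpha z^{|\alpha|}P_\alpha\otimes P'_\alpha,\qquad g_{PP'}(0)=I.$$
Define the other three combinations in the same way. All four agree modulo $z^m$, and
$$g_{PP}\,g_{PP'}^{-1}\,g_{P'P'}\,g_{P'P}^{-1}=I+z^mX+O(z^{m+1}),\qquad X=\sum_{|\alpha|=m}D_\alpha\otimes D_\alpha .$$
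By Lemma 3(c), $X\in\mathfrak g_2$. Since the $D_\alpha$ are real, $X\ne0$. Also $D_\alpha e=D_\alpha^{\mathsf T}e=0$, so both $X$ and $X^{\mathsf T}$ vanish on $e\otimes R+R\otimes e$.

Conjugation by $x^N\otimes y^N$ preserves $\mathfrak g_2$. Hence each weight component $Y$ of $X$ lies in $\mathfrak g_2$, and it has the same vanishing property. Take $Y\ne0$. If its weight is $(0,0)$, it is an interaction. Otherwise it is real and nilpotent, so it is not normal, and $YY^{\mathsf T}-Y^{\mathsf T}Y$ is an interaction. Both cases contradict our assumption. ∎

Apply Lemma 10 to the tensors $\langle wx,yz\rangle$ and $\langle zw,xy\rangle$ in the arguments $(w,x,y,z)$. It gives $(wx)y=w(xy)$. The symmetric operators $L_a$ therefore commute and can be diagonalized together.

This identifies $R$ with the algebra of real functions on a finite set $\Omega$, with $e=1$ and $\langle f,g\rangle=\sum_x\nu(x)f(x)g(x)$. Here $\nu$ is a probability measure of full support. The tensors
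$$E_k(f_1,\dots,f_k)=\sum_x\nu(x)f_1(x)\cdots f_k(x)$$
lie in $\mathcal A$.

**Lemma 11.** The Lie algebra $\mathfrak g_1$ is abelian and consists of symmetric operators, all having $e$ as an eigenvector. Every positive function in $\mathcal A$ is constant, and $\nu$ is uniform.

*Proof.* Suppose $\mathfrak g_1$ contains a nonzero real antisymmetric operator. Then $\mathcal G_1$ contains real orthogonal operators $O\ne I$ arbitrarily close to $I$. We may take $O$ algebraic, since algebraic points are dense in any semialgebraic set defined over the real algebraic numbers.

The function $w=Oe$ is positive, and
$$P(f,g,h)=E_3(w^{-1}Of,\,Og,\,Oh)$$
is a symmetric tensor in $\mathcal A$ with $P(e,g,h)=\langle g,h\rangle$. Lemma 10 gives $P=E_3$, that is, $O(fg)=w^{-1}(Of)(Og)$. So $L_w^{-1}O$ is an algebra automorphism, hence a permutation of $\Omega$. It is close to $I$, so it equals $I$. Then $O=L_w$ is orthogonal and positive definite, forcing $O=I$. This is a contradiction.

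Since $\mathfrak g_1$ is stable under transposition and conjugation, all its elements are symmetric. Their commutators are antisymmetric and must vanish. In particular they commute with $N$, so they preserve its kernel.

If $v\in\mathcal A$ is a positive function, then $L_{\log v}\in\mathfrak g_1$ by Lemma 3(b). This operator has $e$ as an eigenvector, so $v$ is constant. Joining two wires of a product node gives the positive function $\sum_aa^2=1/\nu$, so $\nu$ is uniform. ∎

**Lemma 12.** Let $P\in\mathcal A$ be a real symmetric tensor of arity $k\ge2$, and suppose $C=P(\cdot,\cdot,e,\dots,e)$ is positive definite. Then $P$ is a positive multiple of $E_k(C^{1/2}\cdot,\dots,C^{1/2}\cdot)$.

*Proof.* The operator $C^{-1/2}$ lies in $\mathcal G_1$, so it has $e$ as an eigenvector. Applying it to every wire and rescaling, we may assume $C=I$. We show $P=E_k$ by induction, the case $k=2$ being trivial. The induction hypothesis gives $P(e,\cdot,\dots,\cdot)=E_{k-1}$. By symmetry, $P$ and $E_k$ agree whenever some argument is $e$. Apply Lemma 10. ∎

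### 4.2 The Cube

We now write operators on $R$ as matrices indexed by $\Omega$. If $B,B'\in\mathcal A$, then parallel composition gives $B\circ B'\in\mathcal A$. A rung gives the diagonal operator $\operatorname{Diag}(B)\in\mathcal A$ on $R\otimes R$, with entries $B(x,y)$. Conversely, applying $\operatorname{Diag}(B)$ to $e\otimes e$ recovers $B$ up to a scalar.

Let $\Gamma$ be the graph on $\Omega$ in which distinct $x,y$ are adjacent if $Y(x,y)\ne0$ for some $Y\in\mathfrak g_1$. Let $J$ be its adjacency matrix and $\partial$ its distance function.

**Lemma 13.** The graph $\Gamma$ is a cube $\{\pm1\}^D$. The matrix $t^\partial$ with entries $t^{\partial(x,y)}$ lies in $\mathcal A$ for rational $t$. Every element of $\mathfrak g_1$ is a linear combination of $I$ and the $D$ coordinate flips.

*Proof.* Let $Y\in\mathfrak g_1$ be real, and suppose that no entry of $\exp(tY)$ vanishes identically. Let $\delta(x,y)$ be the order of vanishing of its $(x,y)$ entry at $t=0$.

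If $B\in\mathcal G_1$ is real and algebraic with no zero entry, then Lemma 3(b), applied to $\operatorname{Diag}(B)^2$, gives $\operatorname{Diag}(\log|B|)\in\mathfrak g_2$. Here the logarithm is entrywise. By density, the same holds for $B=\exp(tY)$ with small $t>0$. Dividing by $\log t$ and letting $t\to0$ gives $\operatorname{Diag}(\delta)\in\mathfrak g_2$. Hence $t^\delta\in\mathcal A$ for rational $t$. This polynomial curve equals $I$ at $t=0$, so Lemma 3(c) applies to it.

For large $s$, all entries of $\exp(-sN)$ are positive. Thus $\Gamma$ is connected, and we may take the above $Y$ close to $N$ and nonzero on every edge. Then $\delta=1$ exactly on the edges, so the linear coefficient of $\log t^\delta$ is $J$. This shows $J\in\mathfrak g_1$.

Now take $Y=J$, for which $\delta=\partial$. We obtain $t^\partial\in\mathcal A$, and for small $t$,
$$t^\partial=\exp Y(t),\qquad Y(t)=tJ+O(t^2)\in\mathfrak g_1 .$$
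The matrix $Y(t)$ is supported on the edges and the diagonal. Comparing coefficients of $t^k$ shows that two vertices at distance $k$ are joined by exactly $k!$ shortest paths.

Next we show that $\Gamma$ is bipartite. Put $B=t^\partial$ for small rational $t>0$. The triangle with $B$ on its three sides is a symmetric ternary tensor. Setting one argument to $e$ gives a positive multiple of the positive definite matrix $C=B\circ B^2$. With $K=C^{1/2}$, Lemma 12 gives the star–triangle relation
$$t^{\partial(x,y)+\partial(y,z)+\partial(z,x)}=\kappa(t)\sum_wK(x,w)K(y,w)K(z,w).\tag{6}$$
Taking $x=y=z$ shows that $\kappa(t)\to1$ as $t\to0$.

The matrix $\log C$ lies in $\mathfrak g_1$, so it is supported on the edges and the diagonal. It equals $2t^2+O(t^3)$ on edges and $O(t^2)$ on the diagonal. Hence $K(x,w)=t^{2\partial(x,w)}(1+O(t))$. The right side of (6) therefore vanishes to even order. So the three distances in any triple have even sum. In particular, the ends of an edge are never equidistant from a vertex, and $\Gamma$ is bipartite.

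Foldes [12] proved that a connected bipartite graph is a cube if any two vertices at distance $k$ are joined by exactly $k!$ shortest paths. Thus $\Gamma$ is a cube.

Finally, let $Y\in\mathfrak g_1$. Let $p,r,p',r'$ be its values on the consecutive edges of a square. Evaluating $YJ=JY$ on the two pairs of opposite corners gives $p+r'=r+p'$ and $p+r=p'+r'$. So $p=p'$ and $r=r'$, and $Y$ is constant on the edges in each direction. Its row sums are equal by Lemma 11, so its diagonal is constant too. ∎

Let $\chi_S(x)=x^S$, for $S\subseteq[D]$, be the characters of the cube. They form an orthonormal basis of $R$. Since $\mathcal G_1=\exp\mathfrak g_1$, every element of $\mathcal G_1$ acts by
$$\chi_S\mapsto\gamma\,\tau^S\chi_S\tag{7}$$
for some nonzero $\gamma,\tau_1,\dots,\tau_D$.

**Proposition 14.** The vector $\chi_\emptyset$ is a positive multiple of $u$, and $A\chi_S=\lambda t^S\chi_S$ for real $t_l$ with $0<|t_l|<1$. For each $T_k^W\in\mathcal F$, there are $c>0$ and $\tau\in\mathbb R_{>0}^D$ such that
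$$T^W_k(\chi_{S_1},\dots,\chi_{S_k})=c\,\tau^{S_1}\cdots\tau^{S_k}\,\mathbf 1[S_1\triangle\cdots\triangle S_k=\emptyset].$$

*Proof.* The operator $L^{1/2}$ lies in $\mathcal G_1$, so it has $e$ as an eigenvector. By (2), $u$ is a positive multiple of $e=\chi_\emptyset$.

As $\varepsilon\to0$, the matrix $A'=\varepsilon^NA\varepsilon^N$ tends to $\lambda ee^{\mathsf T}$. Fix a small rational $\varepsilon>0$. The diagonal $(A'\circ I)e$ of $A'$ is then a positive function in $\mathcal A$, hence a constant $\gamma$. The curve $\gamma^{-1}A'\circ z^\partial$ equals $I$ at $z=0$ and $\gamma^{-1}A'$ at $z=1$. By Lemma 3(c), $\gamma^{-1}A'\in\mathcal G_1$. So $A$ has the form (7). The $t_l$ are real because $A$ is real, and $|t_l|<1$ because $\lambda$ is simple and dominant.

For $k\ge2$, apply Lemma 12, and then (7) to $C^{1/2}$. For $k=1$, the tensor is a vector $v$ with $\langle v,e\rangle>0$. For small $\varepsilon$, the function $\varepsilon^Nv$ is positive and hence constant. So $v$ is a positive multiple of $e$. ∎

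## 5 The Dichotomy

We now combine Sections 3 and 4, and then determine how the classification depends on $\Delta$.

**Definition 15.** A block is *$\Delta$-Ising of dimension $D\ge0$* if there are real algebraic numbers $\lambda>0$ and $t_1,\dots,t_D$ with $0<|t_l|<1$, and real algebraic functions $f_S$ $(S\subseteq[D])$ on the block, such that:

1. The $f_S$ are orthonormal on each side, and $f_\emptyset>0$.
2. $M_{ij}=\lambda\sum_St^Sf_S(i)f_S(j)$ for $i\in W_1$ and $j\in W_2$.
3. For each side $W$ and each $1\le k\le\Delta$, there are $c>0$ and $\tau\in\mathbb R^D_{>0}$ such that, for all $S_1,\dots,S_k$,
$$\sum_{i\in W}\mu_if_{S_1}(i)\cdots f_{S_k}(i)=c\,\tau^{S_1}\cdots\tau^{S_k}\,\mathbf 1[S_1\triangle\cdots\triangle S_k=\emptyset].$$

The submatrix of $M$ on $W_1\times W_2$ then has rank $2^D$. Dimension zero means exactly that it has rank one.

**Theorem 16.** Let $\Delta\ge3$, let $M$ be symmetric with nonnegative algebraic entries, and let $\mu$ be positive and algebraic.

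1. If every block is $\Delta$-Ising of dimension zero, then $Z_{M,\mu}$ is computable in polynomial time on all graphs.
2. If every block is $\Delta$-Ising and some block has positive dimension, then $\mathrm{GH}_\Delta(M,\mu)$ is #P-hard, and $\mathrm{PlGH}_\Delta(M,\mu)$ is solved in polynomial time by the FKT algorithm.
3. If some block is not $\Delta$-Ising, then $\mathrm{PlGH}_\Delta(M,\mu)$ is #P-hard.

*Proof.* A block without interactions is $\Delta$-Ising, by Proposition 14 and (1). A block with an interaction gives hardness, by Theorem 9 and Lemma 1. This proves part 3.

For the algorithms, we may assume that $G$ is connected and has an edge. Every coloring of nonzero weight uses one block. If the block is bipartite, there are at most two ways to assign sides to the vertices. Fix these choices, expand each edge by condition 2, and sum over the color of each vertex by condition 3. The result is
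$$\lambda^{|E|}\prod_{v\in V}c_v\ \prod_{l=1}^D\ \sum_{\substack{F\subseteq E\\ \text{all degrees in }F\text{ even}}}\ \prod_{vw\in F}t_l\,\tau_{v,l}\,\tau_{w,l},$$
where $c_v,\tau_v$ depend on the side and degree of $v$. For $D=0$ this is an explicit product. For planar $G$, each inner sum is a weighted count of even subgraphs, which the FKT algorithm computes [11, 14].

It remains to prove hardness in part 2. Take a block with $D\ge1$, and identify $f_S$ with the character $\chi_S$ of $\{\pm1\}^D$. By condition 3 with $k=3$, the product (2) is pointwise multiplication. So all $E_k$ lie in $\mathcal A$. Up to a known factor, networks of these tensors and $A$ compute the partition function of the matrix
$$(x,y)\mapsto\prod_l(1+t_lx_ly_l).$$
It has positive entries and rank $2^D\ge2$. Apply Lemma 6 and the nonplanar forms of Lemmas 1 and 2. ∎

From degree four on, the criterion can be read directly from the entries.

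**Theorem 17.** Let $\Delta\ge4$. A block is $\Delta$-Ising of dimension $D$ if and only if there are real algebraic $a_i>0$ and $t_l$ with $0<|t_l|<1$, and labels $\sigma(i)\in\{\pm1\}^D$, such that
$$M_{ij}=a_ia_j\prod_{l=1}^D\big(1+t_l\sigma_l(i)\sigma_l(j)\big)\qquad(i\in W_1,\ j\in W_2),\tag{8}$$
and, for each side $W$ and each $1\le k\le\Delta$,
$$\sum_{i\in W:\ \sigma(i)=x}\mu_ia_i^k\quad\text{is independent of }x\in\{\pm1\}^D.\tag{9}$$
The "if" direction also holds for $\Delta=3$.

*Proof.* Given (8) and (9), take $f_S(i)=a_i\sigma(i)^S$, normalized on each side. Definition 15 holds with all $\tau_l=1$.

Conversely, fix a side and take $c,\tau$ from condition 3 with $k=4$. Put $g_S=f_S/\tau^S$. For all $S,S'$,
$$\sum_i\mu_i\big(g_Sg_{S'}-g_\emptyset g_{S\triangle S'}\big)(i)^2=c-2c+c=0 .$$
So $\sigma_l=g_{\{l\}}/g_\emptyset$ takes values $\pm1$, and $g_S=f_\emptyset\sigma^S$. Orthonormality forces all $\tau_l=1$. Thus (8) holds with $a=\sqrt\lambda\,f_\emptyset$.

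Now take $S_2=\dots=S_k=\emptyset$ in condition 3. It says that every nontrivial Fourier coefficient of the function of $x$ in (9) vanishes. ∎

**Corollary 18.**

(a) For $\Delta\ge\max(4,q)$, the classification does not depend on $\Delta$, and it holds without a degree bound.

(b) For every $\Delta\ge3$, there is a positive rational matrix $M$ such that $\mathrm{PlGH}_\Delta(M,\mathbf 1)$ is solvable in polynomial time and $\mathrm{PlGH}_{\Delta+1}(M,\mathbf 1)$ is #P-hard.

(c) Let $H$ be a graph, possibly with loops. Suppose some component of $H$ is neither an isolated vertex, nor a complete graph with all loops, nor a loopless complete bipartite graph. Then counting homomorphisms to $H$ is #P-hard on simple planar graphs of maximum degree four.

(d) The path on five vertices satisfies the hypothesis of (c), but its problem is solvable in polynomial time on planar graphs of maximum degree three.

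*Proof.* (a) The $a_i$ take at most $q$ distinct positive values. By the Vandermonde determinant, (9) for $k\le q$ implies (9) for all $k$. The algorithm of Theorem 16 then applies at all degrees, with $\tau_{v,l}=1$ and $c_v=\sum_{i\in W}\mu_if_\emptyset(i)^{\deg v}$.

(b) For $1\le i,j\le\Delta+1$, put
$$M_{ij}=ij\Big(1+\tfrac12(-1)^{i+j}\Big),\qquad\mu_i=\binom{\Delta+1}{i}.$$
This matrix has rank two. In any representation (8), the diagonal forces $a_i$ to be proportional to $i$. Two colors have the same label exactly when their rows are proportional, that is, when they have the same parity. So (9) reads
$$\sum_i(-1)^i\binom{\Delta+1}{i}i^k=0 .$$
This holds for $1\le k\le\Delta$ and fails for $k=\Delta+1$. Replacing color $i$ by $\mu_i$ copies removes the vertex weights.

(c) By (8), a $4$-Ising block is positive on all of $W_1\times W_2$. For a $0$–$1$ matrix, it is therefore complete with all loops or complete bipartite.

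(d) The path $1,2,3,4,5$ has sides $\{2,4\}$ and $\{1,3,5\}$. On the first, take $f_\emptyset=(1,1)/\sqrt2$ and $f_{\{1\}}=(1,-1)/\sqrt2$. On the second, take $f_\emptyset=(1,2,1)/\sqrt6$ and $f_{\{1\}}=(1,0,-1)/\sqrt2$. Conditions 1 and 2 hold with $\lambda=\sqrt3$ and $t_1=1/\sqrt3$.

Reflecting the path shows that every moment with an odd number of factors $f_{\{1\}}$ vanishes. For each side and each $k\le3$, at most two distinct moments remain. They are positive, so $c$ and $\tau$ can be chosen to fit them. The path is therefore $3$-Ising. ∎

The algorithm in (d) amounts to the Boolean signature $[2,1,1,2]$, whose planar tractability is known; see [4].

## Appendix A: Proofs from Section 2

**Proof of Lemma 1.** We first show how to restrict the color of one vertex of degree two. Call a simple plane graph of maximum degree at most $\Delta$ a *strand* if it has two nonadjacent terminals of degree one on its outer face. Its signature $K_{ij}$ is its partition function with the terminals colored $i,j$ and their vertex weights omitted.

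Identifying the terminals of two strands in pairs gives a valid instance, with value $\sum_{i,j}\mu_i\mu_jK_{ij}K'_{ij}$. This is a positive definite inner product. Fix strands whose signatures form a basis of the span of all strand signatures. Pairing with them determines the signature of any strand in a constant number of queries.

Splitting a vertex $v$ of degree two into two terminals produces a strand. So we can compute $\sum_{i\in W}\mu_iK_{ii}$, the partition function with $v$ restricted to a side $W$.

Now take a connected network over $\mathcal F$. After inserting copies of the identity $T_2^{W_1}$, we may view it as a multigraph. Its vertices carry tensors $T_k^W$, and its edges carry $A^0$ or $A^1$. Replace each edge by a path of length $\ell\ge3$. For a bipartite block, take $\ell$ even exactly when the two ends have the same side.

The resulting graph is simple and connected, and has maximum degree at most $\Delta$. Restricting one new vertex to its side forces every vertex onto its side. By (1), the restricted partition function is the value of the network with $A^\ell$ on the corresponding edges.

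Sort the edges into at most four classes, by original exponent and required parity, and use a separate length for each class. As a function of one length $\ell$, the value is $\sum_yc_yy^\ell$. Here $y$ ranges over polynomially many distinct nonzero products of eigenvalues of $A$. In the bipartite case they are positive, so their squares are distinct too. Vandermonde systems recover the coefficients, and we then substitute the original exponents.

Without planarity, use arbitrary strands. ∎

**Proof of Lemma 2.** We use induction on the construction of $\mathcal A$. Gadgets and scalars are immediate.

Let $g$ lie in the Zariski closure of the monoid generated by $g_1,\dots,g_r$. The value of a network with $m$ copies of $g$ is a linear function of the vector $\varphi(g)$ of degree-$m$ monomials in its entries. This vector has polynomial dimension.

For each $i$, the vector $\varphi(g_iw)$ is a linear function of $\varphi(w)$. Start with the empty word, and keep adding words $g_iw$, with $w$ already chosen, as long as this enlarges the span of the vectors $\varphi(w)$. We obtain polynomially many words, each of polynomial length, whose vectors span those of all words.

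This span contains $\varphi(g)$, because a polynomial vanishing on the monoid vanishes at $g$. Solving a linear system expresses the desired value through the networks in which $g$ is replaced by the chosen words. All numbers involved have polynomial bit length. ∎

**Proof of Lemma 3.** Part (a) follows from the definition of $\mathcal A$.

(b) In an eigenbasis, the Zariski closure of the group generated by $g$ is cut out by the multiplicative relations among its eigenvalues. These eigenvalues are positive, so every real power $g^t$ satisfies the same relations. Hence $g^t\in\mathcal G_k$.

(c) Adjoining an invertible member of $\mathcal A$ to the generators defining $\mathcal G_k$ does not change the identity component. So this member normalizes $\mathcal G_k$ and has a power in it.

Let $\pi$ be a rational representation of the normalizer with kernel $\mathcal G_k$. Choose a number field over which $\pi$ and $g$ are defined. For all but finitely many rational $z$, the matrix $\pi(g(z))$ has finite order and entries in this field. Such orders are bounded, so $\pi(g(z))^r=I$ identically for some $r\ge1$. The identity is an isolated solution of $X^r=I$, and $\pi(g(0))=I$. Thus $\pi(g(z))=I$ identically. Taking logarithms near $z=0$ gives the last assertion.

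(d) Put $B(\varepsilon)=\sum_j\varepsilon^{w_j}B_j$ and $D(\varepsilon)=\sum_j\varepsilon^{w_j}P_j$. There are constants $c,C>0$ such that, for all $j$,
$$B_j\preceq C(P_0+\dots+P_j),\qquad B_0+\dots+B_j\succeq cP_j .$$
For $0<\varepsilon\le1$, it follows that
$$\frac{c}{r+1}D(\varepsilon)\preceq B(\varepsilon)\preceq(r+1)C\,D(\varepsilon).$$
The logarithm is operator monotone, so $\log B(\varepsilon)-\log D(\varepsilon)$ is bounded. Therefore $\log B(\varepsilon)/\log\varepsilon\to\sum_jw_jP_j$. By (b), this limit lies in $\mathfrak g_1$. ∎
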